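# Separating the splitting numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relative to large cardinals, it is consistent that the splitting number is smaller than the countably splitting number.

*Subject classification:* 03E17, 03E35, 03E55.

## 0. Introduction

Zapletal [Z] showed that many cardinal invariants $\mathfrak y$ have an optimal forcing iteration, one which verifies every forceable inequality $\mathfrak x<\mathfrak y$ with $\mathfrak x$ tame. He asked what happens for other invariants. This paper settles an old problem about two tame invariants for which no such iteration is known.

**0.1. Definition.** A set $x\subset\omega$ *splits* $b$ if $b\cap x$ and $b\setminus x$ are both infinite. The number $\mathfrak s$ is the least size of a family such that every infinite subset of $\omega$ is split by a member of it. The number $\mathfrak s_\omega$ is the least size of a family such that any countably many infinite subsets of $\omega$ are split by a single member of it.

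The invariant $\mathfrak s_\omega$ goes back to Malykhin. The question whether $\mathfrak s=\mathfrak s_\omega$ is usually attributed to Steprāns; see [KW, Br, Bl]. Kamburelis and Węglorz [KW] proved $\mathfrak s_\omega\le\max(\mathfrak b,\mathfrak s)$, and Brendle [Br] proved $\min(\mathrm{cov}(\text{meager}),\mathfrak s_\omega)\le\mathfrak s$. A weaker variant of $\mathfrak s_\omega$ is provably equal to $\mathfrak s$ [MRS]. A model separating the two numbers must therefore have many dominating reals and few Cohen reals. Moreover, the usual iteration theorems for splitting families are of no help, since they preserve the splitting of countably many sets at once.

**0.2. Theorem.** *If there is a proper class of Woodin cardinals, then some generic extension of $L(\mathbb R)$ satisfies ZFC and*
$$\aleph_1=\mathfrak s<\mathfrak s_\omega=\mathfrak c=\aleph_2 .$$

The theorem has three further consequences.

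* No model is optimal for increasing $\mathfrak s_\omega$. The inequalities $\mathfrak s<\mathfrak s_\omega$ and $\mathfrak b<\mathfrak s_\omega$ are both consistent, the latter by [Sh], while their conjunction contradicts [KW].
* In the model, $\mathfrak s=\aleph_1$ and there is no club-splitting sequence of length $\omega_1$, since such a sequence witnesses $\mathfrak s_\omega=\aleph_1$. This answers the first part of [BR, Question 47].
* In the model, $\mathfrak s$ is smaller than Raghavan's partition splitting number $\mathfrak s(\mathfrak{pr})$ [R]; see Subsection 3.5.

The model comes from a variation of Woodin's $P_{max}$ [W, L2], in the format with histories used by Shelah and Zapletal [SZ]. There are two new ingredients. The first is a quantitative property of splitting families which survives limits of decreasing sequences of conditions. The second is Theorem 2.1.3. It shows that a countable model can be iterated so that this property is kept, while no set in any iterate splits all members of a fixed countable family. Keeping a real generic over a suitably chosen forcing extension is a familiar theme, recently studied by Schilhan [Sc] under the name of universality.

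I do not know whether the large cardinals can be removed. I also do not know whether $\mathfrak s<\mathfrak s_\omega$ holds in a set forcing extension of $V$. That would be needed to conclude that $\mathfrak s_\omega$ cannot be isolated in the exact sense of [Z].

Section 1 introduces the quantitative splitting property. Section 2 contains the main combinatorial argument, and Section 3 builds the model. Only Section 3 uses large cardinals, through the following known results. Here $\mathbb Q_{<\delta}$ is the countably based stationary tower.

**0.3. Fact.** (Woodin [L1]) *If $\delta$ is Woodin and $G\subset\mathbb Q_{<\delta}$ is generic, then the generic ultrapower embedding $j$ has critical point $\omega_1$, and its target is closed under countable sequences in $V[G]$. A condition $S$ is in $G$ if and only if $j''\bigcup S\in j(S)$.*

A countable transitive model is *iterable* if all its iterated generic ultrapowers of countable length, by the tower at its distinguished Woodin cardinal, are wellfounded.

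**0.4. Fact.** (Woodin [SZ, proof of Corollary 1.8]) *Let $\delta<\lambda$ be a Woodin and a measurable cardinal. If $\chi$ is large and $Y\prec H_\chi$ is countable and contains them, then the transitive collapse of $Y\cap V_\lambda$ is iterable.*

**0.5. Fact.** (Martin, Steel, Woodin [L1]) *If there is a proper class of Woodin cardinals, then every set of reals in $L(\mathbb R)$ is $\kappa$-homogeneously Suslin for every $\kappa$.*

A *measure* is a finite, nonnegative, finitely additive measure on $\mathcal P(\omega)$. It is *diffuse* if it vanishes on finite sets. Every measure $\rho$ is the sum of a countably additive part $\rho^{\rm at}$ and a diffuse part $\rho^{\rm df}$. A *P-measure* is a diffuse probability measure $\mu$ such that every decreasing sequence of sets $B_n$ has a pseudointersection of measure $\inf_n\mu(B_n)$. Models are transitive. A subset of a poset is *directed* if any two of its elements have a lower bound in it.

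## 1. Splitters

We consider forcings which add a two-coloring of $\omega$. They can meet any dense set at random in such a way that each integer keeps the option of a prescribed color with high probability.

### 1.1. Labels and lotteries

A *label* is a triple $h=(s^0,s^1,z)$ of pairwise disjoint subsets of $\omega$ with $s^0,s^1$ finite. Write $z^i=s^i\cup z$. Put $h'\le h$ if $s^i\subset s'^i$ and $z'^i\subset z^i$ for both $i\in2$. The largest label is $(\emptyset,\emptyset,\omega)$.

A *labelled poset* is a poset with an order preserving map $p\mapsto h_p=(s^0_p,s^1_p,z_p)$ to labels. It must have a largest element $1$, which carries the largest label. For $q\le p$ let
$$L^i(p,q)=z^i_p\setminus z^i_q .$$
This is a cofinite subset of $z_p\setminus z_q$.

A *lottery* below $p$ is a finitely supported probability distribution on conditions $q\le p$, called its *outcomes*. Its *$i$-loss* is $\max_m\Pr(m\in L^i(p,q))$. Three observations will be used throughout.

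* The expected value of $\rho(L^i(p,q))$ is at most $\rho(\omega)$ times the $i$-loss.
* Upper bounds for losses add up when lotteries are performed in succession.
* Conditioning on an event of probability at least $1/2$ at most doubles the loss.

**1.1.1. Lemma.** *Let $E$ be a set of conditions below $p$, let $i\in 2$ and $\varepsilon>0$. Either there is a lottery with outcomes in $E$ and $i$-loss less than $\varepsilon$, or there is a probability measure $\rho$ with $\rho(L^i(p,q))\ge\varepsilon$ for all $q\in E$.*

*Proof.* Suppose there is no such $\rho$. By compactness of the space of probability measures, there is a finite $E_0\subset E$ for which there is no such $\rho$. Consider the finite zero-sum game in which one player picks $q\in E_0$ and the other picks an atom of the algebra generated by the sets $L^i(p,q)$, $q\in E_0$. The first player pays $1$ if the atom is contained in $L^i(p,q)$. The value of the game is less than $\varepsilon$, and the minimax theorem gives the lottery. ∎

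**1.1.2. Definition.** In a labelled poset, $e(p)$ is the infimum of all $\varepsilon>0$ with the following property: for every $i\in2$ and every probability measure $\rho$, there is $q\le p$ such that $\rho(L^i(p,r))<\varepsilon$ for all $r\le q$.

The poset is a *splitter* if $e(1)=0$ and the set $\{p:e(p)<\varepsilon,\ z_p\cap n=\emptyset\}$ is dense for all $\varepsilon>0$ and $n\in\omega$.

By Lemma 1.1.1, if $e(p)<\varepsilon$ and $D$ is dense below $p$, then for each $i$ there is a lottery below $p$ with outcomes in $D$ and $i$-loss less than $\varepsilon$. The set $D$ need not be open.

A name $\dot x$ *obeys the labels* if every $p$ forces $s^1_p\subset\dot x$ and $s^0_p\cap\dot x=\emptyset$.

**1.1.3. Lemma.** *If $\dot x$ obeys the labels of a splitter and $b\subset\omega$ is infinite, then some condition forces that $\dot x$ splits $b$.*

*Proof.* Apply $e(1)=0$ to a two-valued diffuse measure concentrating on $b$. This gives $q$ such that $b\cap z_r$ is infinite for all $r\le q$. Let $r\le q$, $i\in2$ and $n\in\omega$. Strengthen $r$ so that $e(r)<1$, and pick $m\in b\cap z_r\setminus n$. Using the point mass at $m$, find an extension of $r$ below which $m$ always stays in $z^i$. A further extension has $m\notin z$, and hence $m\in s^i$. So $q$ is as required. ∎

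### 1.2. Presplitters

In applications, lotteries will be available only for some dense sets. This turns out to be enough.

**1.2.1. Definition.** A *presplitter* is a labelled poset $\Sigma$ with a function $d:\Sigma\to[0,1]$ and a nonempty family $\mathcal D$ of subsets of $\Sigma$, such that $d(1)=0$ and the following holds. For all $\sigma\in\Sigma$, $i\in2$, $D\in\mathcal D$, $n\in\omega$ and $\varepsilon>0$, there is a lottery below $\sigma$ with $i$-loss less than $d(\sigma)+\varepsilon$ whose outcomes $\tau$ satisfy $\tau\in D$, $d(\tau)<\varepsilon$ and $z_\tau\cap n=\emptyset$.

Let $Q(\Sigma)$ consist of the pairs $(\sigma,\nu)$ where $\sigma\in\Sigma$, $\nu$ is a diffuse measure, and
$$\nu(\omega\setminus z_\sigma)+d(\sigma)\,\nu(\omega)<1 .$$
Put $(\tau,\nu')\le(\sigma,\nu)$ if $\tau\le\sigma$ and $\nu'\ge\nu$. The label of $(\sigma,\nu)$ is $h_\sigma$.

**1.2.2. Lemma.** *$Q(\Sigma)$ is a splitter and $e(\sigma,0)\le d(\sigma)$. For every $D\in\mathcal D$, the conditions with first coordinate in $D$ are dense.*

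*Proof.* For a diffuse measure $\nu$ write $w=1+\nu(\omega)$. First I show that
$$\text{if }\nu=0\text{ or }\nu(\omega\setminus z_\tau)+w\,d(\tau)<1,\quad\text{then}\quad e(\tau,\nu)\le w\,d(\tau).$$
Let $i$, a probability measure $\rho$ and $\gamma>0$ be given. Choose $n$ with $\rho^{\rm at}(\omega\setminus n)<\gamma$. For any $\varepsilon>0$, some outcome $\tau'$ of a suitable lottery below $\tau$ satisfies $d(\tau')<\varepsilon$, $z_{\tau'}\cap n=\emptyset$ and
$$(\rho+\nu)(L^i(\tau,\tau'))<w(d(\tau)+\varepsilon).$$
Let $\nu'=\nu+\gamma^{-1}\rho^{\rm df}{\restriction}z_{\tau'}$. If $\varepsilon$ is small enough, then $(\tau',\nu')$ is a condition. Every extension $(\tau'',\nu'')$ of it satisfies $\rho^{\rm df}(z_{\tau'}\setminus z_{\tau''})<\gamma$. Also $\rho^{\rm at}(z_{\tau'})<\gamma$. Therefore $\rho(L^i(\tau,\tau''))<w(d(\tau)+\varepsilon)+2\gamma$, which proves the assertion.

Now let $(\sigma,\nu)$, $D$, $n$ and $\varepsilon$ be given. Some outcome $\tau$ of the lottery in Definition 1.2.1 satisfies
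$$\nu(\omega\setminus z_\tau)\le\nu(\omega\setminus z_\sigma)+(d(\sigma)+\varepsilon)\nu(\omega).$$
For small $\varepsilon$ we get $\nu(\omega\setminus z_\tau)+w\,d(\tau)<1$. Then $(\tau,\nu)$ is a condition with $\tau\in D$, $z_\tau\cap n=\emptyset$ and $e(\tau,\nu)\le w\varepsilon$. ∎

### 1.3. Aligned measures

For a filter $G$ on a labelled poset and a measure $\rho$ in the ground model, write $\rho^i(G)=\inf_{p\in G}\rho(z^i_p)$.

**1.3.1. Definition.** Let $P$ be a splitter, $\mu$ a P-measure, and $\dot\mu$ a name for a probability measure extending $\mu$. The name $\dot\mu$ is *aligned* if the following is forced. For each $i\in2$ there is a probability measure $\mu^i\le2\dot\mu$ extending $\mu$ such that
$$\int\rho_m^i(G)\,d\mu^i(m)\ \ge\ \inf_{p\in G}\int\rho_m(z^i_p)\,d\mu(m)\tag{$*$}$$
for every ground model sequence $\langle\rho_m:m\in\omega\rangle$ of probability measures.

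Aligned names will be constructed in Lemma 3.2.1.

## 2. Thin sequences

### 2.1. The preservation theorem

A *progression* is an infinite arithmetic progression in $\omega$. A set is *small* if every progression contains a progression disjoint from it. The small sets form an ideal containing the finite sets. For an increasing sequence $\vec a=\langle a_k:k\in\omega\rangle$ of natural numbers, let $a_{>k}=\{a_l:l>k\}$.

**2.1.1. Definition.** Let $M$ be a model of ZFC, and let $\mu$ be a diffuse probability measure in $M$. The sequence $\vec a$ is *thin over* $(M,\mu)$ if the following hold.

* **(T1)** For every sequence $\langle Y_m\rangle\in M$ with $\mu(Y_m)\to1$, we have $a_{>k}\subset Y_{a_k}$ for all but finitely many $k$.
* **(T2)** For every sequence $\langle\pi_m\rangle\in M$ of functions $\omega\to\omega$ with finite range, $|\pi_{a_k}''a_{>k}|/k\to0$.
* **(T3)** For every $y\in\mathcal P(\omega)^M$, the set $\{k:a_k\in y\}$ or its complement is small.

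By (T3), no set in $M$ splits all of the countably many sets $\{a_k:k\in I\}$, where $I$ is a progression. The other two clauses are there to make (T3) preservable. Clause (T1) has two consequences.

* **(T4)** For every $g\in\omega^\omega\cap M$, we have $a_{k+1}>g(a_k)$ for all but finitely many $k$.
* **(T5)** If $\langle Y_{n,m}\rangle\in M$ and $\lim_m\mu(Y_{n,m})=1$ for each $n$, then $a_{>k}\subset Y_{a_{k-1},a_k}$ for all but finitely many $k$.

For (T4), apply (T1) to cofinite sets. For (T5), take $g\in M$ tending to infinity so slowly that $\mu(\bigcap_{n\le g(m)}Y_{n,m})\to1$. By (T4), eventually $g(a_k)\ge a_{k-1}$, so (T1) applies.

**2.1.2. Lemma.** *If $M$ is countable, there is a sequence thin over $(M,\mu)$.*

*Proof.* Enumerate the objects mentioned in (T1)–(T3). Build decreasing sets $B_k\in M$ of positive measure, starting with $B_0=\omega$. Choose $a_k\in B_k$ above the previous terms, so large that the intersection of $B_k$ with the sets $Y_{a_k}$ of the first $k$ sequences has positive measure. Let $B_{k+1}$ be a positive subset of this intersection on which the functions $\pi_{a_k}$ of the first $k$ sequences, and the characteristic functions of the first $k$ sets, are constant. ∎

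**2.1.3. Theorem.** *Let $M$ be a model of ZFC in which $P$ is a splitter, $\mu$ is a P-measure and $\dot\mu$ is aligned. Let $\vec a$ be thin over $(M,\mu)$. Then there is a presplitter $(\Sigma,d,\mathcal D)$ which contains $P$ as a labelled subposet, with $d=e^M$ on $P$ and $|\mathcal D|\le|M|$, and which has the following property. Every directed $K\subset\Sigma$ meeting all sets in $\mathcal D$, in any outer model, determines an $M$-generic filter $G\subset P$ such that*

1. *$K\cap P\subset G$;*
2. *for each $\sigma\in K$ there is $p\in G$ with $s^0_\sigma\subset s^0_p$ and $s^1_\sigma\subset s^1_p$;*
3. *$\vec a$ is thin over $(M[G],\dot\mu/G)$.*

The proof occupies the rest of this section. We will maintain two shrinking reservoirs $y^0,y^1\in M[G]$ and force each $a_k$ into one of them. Forcing it into $y^i$ will incur little $i$-loss.

### 2.2. One step

In this subsection we work in $M$. Names are taken from a fixed set of representatives. Fix names for the measures $\mu^0,\mu^1$ of Definition 1.3.1.

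In a generic extension $M[G]$, let $\mathbb A$ be the measure algebra obtained by completing $\mathcal P(\omega)^M$ in the pseudometric $\mu(B\triangle B')$. For $y\subset\omega$, the function $B\mapsto\mu^i(y\cap B)$ on $\mathcal P(\omega)^M$ is dominated by $\mu$. So it has a Radon–Nikodym derivative on $\mathbb A$. Let $\mathrm{sp}^i(y)\in\mathbb A$ be the support of this derivative. The following properties are immediate.

* **(S1)** The map $\mathrm{sp}^i$ preserves finite unions, $\mathrm{sp}^i(\omega)=1$, and $\mathrm{sp}^i(y\cap B)=\mathrm{sp}^i(y)\wedge B$ for $B\in M$.
* **(S2)** If each $B_n$ is in $M$ and $\mu^i(y\cap B_n)\to0$, then $\mu(B_n\wedge\mathrm{sp}^i(y))\to0$.
* **(S3)** If $\dot\mu(Y_m)\to1$, then $\mu(\mathrm{sp}^i(y)-\mathrm{sp}^i(y\cap Y_m))\to0$.

Write $\mathrm{sp}(y^0,y^1)=\mathrm{sp}^0(y^0)\wedge\mathrm{sp}^1(y^1)$.

**2.2.1. Definition.** A *configuration* is a tuple $c=(p,B,\dot y^0,\dot y^1,\eta)$ such that $p\in P$, $B\subset\omega$, the $\dot y^i$ are names for subsets of $\omega$, $e(p)<\eta\le1/4$, and
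$$p\Vdash\mu(B-\mathrm{sp}(\dot y^0,\dot y^1))<\eta .$$
It is *trivial* if $B,\dot y^0,\dot y^1$ are all equal to $\omega$. The loss of a lottery on configurations is computed from their first coordinates.

**2.2.2. Lemma.** *Let $c$ be a configuration and $i\in2$. Let $C^i(c)$ be the set of $m\in B$ for which there is a lottery below $p$, of $i$-loss less than $4\eta$, whose outcomes $q$ satisfy $e(q)<\eta$ and $q\Vdash m\in\dot y^i$. Then $\mu(B\setminus C^i(c))\le2\eta$.*

*Proof.* Let $B'=B\setminus C^i(c)$. For $m\in B'$, Lemma 1.1.1 gives a probability measure $\rho_m$ such that $\rho_m(L^i(p,q))\ge4\eta$ whenever $q\le p$, $e(q)<\eta$ and $q\Vdash m\in\dot y^i$. Choose the other $\rho_m$ arbitrarily. For $q\le p$ put
$$B_q=\{m\in B':\rho_m(L^i(p,q))\le3\eta\}.$$

Let $G$ be generic with $p\in G$. If $m\in y^i\cap B'$, then $\rho^i_m(G)\le\rho_m(z^i_p)-4\eta$. So for $q\in G$ below $p$, the nonnegative function $m\mapsto\rho_m(z^i_q)-\rho_m^i(G)$ is at least $\eta$ on $y^i\cap B_q$. By $(*)$, its $\mu^i$-integral can be made arbitrarily small by the choice of $q\in G$. By (S2) and the definition of a configuration, some $q\in G$ has $\mu(B_q)<\eta$.

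Thus the conditions $q$ with $\mu(B_q)<\eta$ are dense below $p$. Take a lottery on them with $i$-loss less than $\eta$. By Markov's inequality, each $m\in B'$ belongs to $B_q$ with probability at least $2/3$. Integration with respect to $\mu$ gives $\frac23\mu(B')\le\eta$. ∎

A *task* is a tuple $T=(D,\langle\dot Y_m\rangle,\langle\dot\pi_m\rangle,r)$. Here $D\subset P$ is open dense, $r\ge1$ is an integer, and it is forced that $\dot\mu(\dot Y_m)\to1$ and that each $\dot\pi_m:\omega\to\omega$ has finite range.

Put $T'\le T$ if $D'\subset D$, $r'\ge r$, and it is forced for all $m$ that $\dot Y'_m\subset\dot Y_m$ and that $\dot\pi_m$ is constant on the fibers of $\dot\pi'_m$. The set of tasks is directed. The *trivial task* has $D=P$, $\dot Y_m=\omega$, $\dot\pi_m=0$ and $r=1$.

A configuration $c'$ *executes $T$ at $m$ with sign $i$* after $c$ if:

* **(E1)** $p'\le p$, $p'\in D$, $z_{p'}\cap(m+1)=\emptyset$, and $\eta'=16^{-m}$;
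* **(E2)** $p'\Vdash m\in\dot y^i$;
* **(E3)** there are ground model functions $f^0,f^1$ with finite range such that for both $l\in2$, the condition $p'$ forces $\dot y'^l\subset\dot y^l\cap\dot Y_m$ and $\dot\pi_m=f^l$ on $\dot y'^l$.

**2.2.3. Lemma.** *To each configuration $c$ and task $T$ one can assign a set $Z(c,T)\subset B\setminus\{0\}$, and lotteries $\Lambda(c,T,i,m)$ for $i\in2$ and $m\in Z(c,T)$, so that the following hold.*

1. *$\mu(B\setminus Z(c,T))\le12\sqrt\eta$.*
2. *$\Lambda(c,T,i,m)$ has $i$-loss less than $7\eta$, and its outcomes $c'$ execute $T$ at $m$ with sign $i$ after $c$.*
3. *For every $i$ and every task $T'$, as $m\to\infty$ in $Z(c,T)$,*
$$\mu\bigl\{n\in Z(c,T):\ \Pr\nolimits_{\Lambda(c,T,i,m)}\bigl(n\notin Z(c',T')\bigr)>4\sqrt\eta\bigr\}\to0 .$$
4. *If $c$ and $T$ are trivial, then $Z(c,T)=\omega\setminus\{0\}$ and all outcomes are trivial.*

*Proof.* If $c$ and $T$ are trivial, use any lottery of $i$-loss less than $\eta$ on trivial configurations satisfying (E1). In this case (3) follows from (1) for the outcomes and Markov's inequality.

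Otherwise, fix $i$ and put $\eta_t=2^{-t}\eta$. We first build a random sequence of configurations
$$c_t=(p_t,B_t,\dot y^0,\dot y^1,\eta_t),\qquad c_0=c,$$
which does not depend on $m$. Given $c_t$, consider the conditions $q\le p_t$ with $e(q)<\eta_{t+1}$ for which there are $B'\subset B_t$ and $n\in\omega$ such that $\mu(B_t\setminus B')<\eta_t$ and $q$ forces
$$\mu(B'-\mathrm{sp}(\dot y^0,\dot y^1))<\eta_{t+1},$$
$$\forall m\ge n\quad\mu\bigl(\mathrm{sp}(\dot y^0,\dot y^1)-\mathrm{sp}(\dot y^0\cap\dot Y_m,\dot y^1\cap\dot Y_m)\bigr)<\eta_{t+1}.$$
These conditions are dense below $p_t$, by (S3) and because the ground model sets are metrically dense in $\mathbb A$. Choose $p_{t+1}=q$ among them by a lottery of $i$-loss less than $\eta_t$, and let $B_{t+1}$ be the corresponding $B'$. Let $n_{t+1}$ bound the finitely many numbers $n$ which can occur at this stage.

Always $\mu(B\setminus\bigcap_{u\le t}C^i(c_u))\le2\eta+4\eta$, by Lemma 2.2.2. Hence the decreasing sets
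$$Z_t=\Bigl\{m\in B:\Pr\Bigl(m\in\bigcap_{u\le t}C^i(c_u)\Bigr)\ge1-\sqrt\eta\Bigr\}$$
satisfy $\mu(B\setminus Z_t)\le6\sqrt\eta$. As $\mu$ is a P-measure, they have a pseudointersection $Z^i\subset B$ with the same bound. Discard finitely many points of $Z^i$, so that for each $m\in Z^i$ there is $t$ with $1\le t\le m$, $m\in Z_t$ and $m\ge n_t$. Let $t(m)$ be the largest such $t$. Then $t(m)\to\infty$. Put $Z(c,T)=Z^0\cap Z^1$. This gives (1).

For $m\in Z(c,T)$ and $t=t(m)$, the lottery $\Lambda(c,T,i,m)$ has three phases. The first chooses $c_t$, conditioned on the event $m\in C^i(c_t)$, which has probability at least $1/2$. Its $i$-loss is less than $4\eta$. The second uses the lottery witnessing $m\in C^i(c_t)$ to force $m\in\dot y^i$. Its $i$-loss is less than $4\eta_t\le2\eta$.

For the third phase, argue in a generic extension whose filter contains the condition obtained so far. There
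$$\mu\bigl(B_t-\mathrm{sp}(y^0\cap Y_m,y^1\cap Y_m)\bigr)<2\eta_t .$$
For $l\in2$, the element $\mathrm{sp}^l(y^l\cap Y_m)$ is the join of the finitely many elements $\mathrm{sp}^l(y^l\cap Y_m\cap\pi_m^{-1}\{v\})$. Make these disjoint, approximate them by a ground model partition of $\omega$, and let $f^l$ take the value $v$ on the $v$-th piece. Put
$$y'^l=\{n\in y^l\cap Y_m:\pi_m(n)=f^l(n)\}.$$
By (S1), a good enough approximation gives $\mu(B_t-\mathrm{sp}(y'^0,y'^1))<2\eta_t$. So there is a ground model set $B'\subset B_t$ with
$$\mu(B_t\setminus B')<2\eta_t\quad\text{and}\quad\mu(B'-\mathrm{sp}(y'^0,y'^1))<16^{-m}.$$
The conditions $p'$ which decide such $f^0,f^1,B'$, satisfy (E1) and have $e(p')<16^{-m}$ are dense. The third phase is a lottery on them with $i$-loss less than $\eta_t$. This gives (2).

For (3), note that every $n\in Z_t$ satisfies $\Pr(n\notin B_t)\le2\sqrt\eta$ in this lottery, and that $Z(c,T)\setminus Z_t$ is finite. By (1), every outcome satisfies
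$$\mu(B_t\setminus Z(c',T'))\le2\eta_t+12\cdot4^{-m}.$$
The right side tends to $0$. By Markov's inequality, so does the measure of the set of $n$ with $\Pr(n\in B_t\setminus Z(c',T'))>2\sqrt\eta$. ∎

Fix such an assignment in $M$, together with witnesses $f^0,f^1$ for each outcome of each lottery.

### 2.3. The presplitter

Let $c^*$ be a trivial configuration and $\mathcal T$ a finite set of tasks. Define finite sets $\mathcal C_m$ by recursion. Put $\mathcal C_0=\{c^*\}$. Obtain $\mathcal C_m$ by adding to $\mathcal C_{m-1}$ the outcomes of all lotteries $\Lambda(c,T,i,m)$ which are defined, for $c\in\mathcal C_{m-1}$, $T\in\mathcal T$ and $i\in2$. The sequence $\langle\mathcal C_m\rangle$ is in $M$.

**2.3.1. Claim.** *There is a number $k(c^*,\mathcal T)\ge4$ with the following property. Let $k\ge k(c^*,\mathcal T)$, $c\in\mathcal C_{a_{k-1}}$, $T,T'\in\mathcal T$ and $i\in2$, and suppose $a_{>k-1}\subset Z(c,T)$. Then in the lottery $\Lambda(c,T,i,a_k)$:*

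1. *$\Pr(a_{>k}\not\subset Z(c',T'))\le4k\sqrt\eta$, where $\eta$ is the last entry of $c$;*
2. *for each outcome, both $f^0$ and $f^1$ take at most $k/r$ values on $a_{>k}$, where $r$ is the last entry of $T$;*
3. *for each outcome, all elements of $s^0_{p'}\cup s^1_{p'}$ are less than $a_{k+1}$.*

*Proof.* Let $Y_{n,m}$ be the complement of the union of the exceptional sets in Lemma 2.2.3(3), taken over all $c\in\mathcal C_n$, $T,T'\in\mathcal T$ and $i\in2$ with $m\in Z(c,T)$. By (T5), for large $k$, each single element of $a_{>k}$ falls outside $Z(c',T')$ with probability at most $4\sqrt\eta$.

Let $\pi_m$ code membership in all sets $Z(c',T')$ with $c'\in\mathcal C_m$ and $T'\in\mathcal T$, together with the values of all functions $f^l$ attached to the lotteries used to form $\mathcal C_m$. By (T2), for large $k$, the function $\pi_{a_k}$ takes at most $k/r$ values on $a_{>k}$, for every $r$ occurring in $\mathcal T$. This gives (2). It also gives (1), by a union bound over one representative of each value. Clause (3) follows from (T4). ∎

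A *position* is a sequence $\langle c_k,T_k,O_k:k_0\le k\le k_1\rangle$ with $k_0<k_1$, together with signs $i_k\in2$ for $k_0\le k<k_1$. We require that $c_{k_0}$, $T_{k_0}$ and $T_{k_0+1}$ are trivial and that $O_{k_0}=O_{k_0+1}=\emptyset$. For $k_0\le k<k_1$ we require:

* $T_{k+1}\le T_k$ and $k\ge k(c_{k_0},\{T_{k_0},\dots,T_{k+1}\})$;
* $c_{k+1}$ is an outcome of $\Lambda(c_k,T_k,i_k,a_k)$, and $a_{>k}\subset Z(c_{k+1},T_{k+1})$;
* $O_k\subset O_{k+1}\subset\omega$, and all elements of $O_{k+1}\setminus O_k$ are greater than $k$;
* $i_k=0$ if $k\in O_k$.

Write $p_k$ for the first entry of $c_k$. The label of a position ending at $k$ is obtained from $h_{p_k}$ by removing from all three coordinates the set
$$W_k=\bigcup_{l\in O_k}\{m:a_{l-1}<m<a_{l+1}\}.$$
Its value of $d$ is $2^{1-k}$.

Let $\Sigma$ consist of $P$ and all positions. A position lies below those of its initial segments which are positions, and below every $p\ge p_{k_0}$ in $P$. The labelling preserves order: by Claim 2.3.1(3), the set $W_{k+1}\setminus W_k$ is disjoint from $s^0_{p_k}\cup s^1_{p_k}$.

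The family $\mathcal D$ consists of the following sets:

* for each task $T$, the positions whose last task is $\le T$;
* for each progression $I$, the positions whose last set $O_k$ contains a progression included in $I$.

**2.3.2. Claim.** *$\Sigma$ is a presplitter.*

*Proof.* Fix $i\in2$ and a position $\sigma$ ending at $k$. Let $T_{k+1}$ be any task allowed by the first requirement above; $T_k$ itself is always allowed. Let $i_k=0$ if $k\in O_k$, and $i_k=i$ otherwise.

The configuration $c_k$ has $\eta=16^{-a_{k-1}}\le16^{1-k}$. By Claim 2.3.1(1), an outcome of $\Lambda(c_k,T_k,i_k,a_k)$ is illegal with probability at most $k4^{2-k}\le1/2$. Condition on the outcome being legal, and keep $O_{k+1}=O_k$. The resulting lottery on positions has $i_k$-loss less than $14\cdot16^{1-k}<2^{-k}$.

The same bound holds for its $i$-loss. Indeed, if $i_k\ne i$ then $k\in O_k$, so by (E1) all elements of $z_\sigma$ are at least $a_{k+1}$. By Claim 2.3.1(3), such a number belongs to $z^0_{p_{k+1}}$ exactly when it belongs to $z^1_{p_{k+1}}$.

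Thus any finite number of steps can be performed with total $i$-loss less than $2^{1-k}=d(\sigma)$. Enough steps make $d$ as small, and the elements of $z$ as large, as we wish. The sets in $\mathcal D$ are met as follows.

* Given a task $T$, choose $T'\le T,T_k$. Keep the task $T_k$ until the index is large enough for $T'$ to be allowed, and then switch to $T'$.
* Given a progression $I$, divide $I\setminus(k+1)$ into $v$ disjoint progressions. In the first step add one of them, chosen uniformly at random, to $O_k$. Each number lies in at most two of the intervals $(a_{l-1},a_{l+1})$, so this increases the loss by at most $2/v$.

Finally, let $p\in P$ and let $\eta>0$ be small. A lottery of $i$-loss less than $e(p)+\eta$ leads to conditions $q$ with $e(q)<\eta$. For each such $q$ take the trivial configuration $(q,\omega,\omega,\omega,\eta)$ and a large $k_0$. Perform one step with the trivial task and sign $i$. This costs less than $7\eta$, and every outcome is a position by Lemma 2.2.3(4). Then continue as above. The total loss exceeds $e(p)$ by as little as we wish. ∎

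*Proof of Theorem 2.1.3.* Let $K$ be directed and meet all sets in $\mathcal D$. The positions in $K$ are initial segments of a single infinite sequence. Let $G$ be the filter generated by its conditions $p_k$. Every task is above almost all $T_k$, so $G$ is $M$-generic by (E1). Clauses (1) and (2) are clear.

Let $y^0_k,y^1_k$ be the values of the names in $c_k$. By (E2) and (E3),
$$a_l\in y^{i_l}_l\subset y^{i_l}_{k+1}\qquad\text{whenever }l>k\ge k_0 .$$
Take sequences $\langle Y_m\rangle,\langle\pi_m\rangle\in M[G]$ as in (T1) and (T2), and any $r\ge1$. They come from some task $T$, and $T_k\le T$ for all large $k$. For these $k$, (E3) gives $a_{>k}\subset Y_{a_k}$, and Claim 2.3.1(2) gives $|\pi_{a_k}''a_{>k}|\le2k/r$. So (T1) and (T2) hold over $M[G]$.

For (T3), let $y\in\mathcal P(\omega)^{M[G]}$, and use a task in which every $\pi_m$ is the characteristic function of $y$. For some $k$, the set $y$ agrees on $y^0_{k+1}$ with a union of fibers of $f^0$, and so with a set $B\in M$. Hence
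$$\{l>k:a_l\in y\triangle B\}\subset\{l:i_l=1\}.$$
The set on the right is disjoint from $\bigcup_kO_k$, so it is small. Now (T3) for $y$ follows from (T3) for $B$. ∎

## 3. The model

Assume that there is a proper class of Woodin cardinals. Adding a Cohen subset of $\omega_1$ changes neither this assumption nor $L(\mathbb R)$, so assume $\diamondsuit$ as well.

### 3.1. Systems and iterations

The first lemma is a standard tool of the $P_{max}$ method, due to Woodin. I include the proof for the stationary tower.

**3.1.1. Lemma.** *Let $A\subset H_{\aleph_1}$ be in $L(\mathbb R)$ and let $u\in H_{\aleph_1}$. There is a countable iterable model $N$ of ZFC $+\ \diamondsuit$ with a Woodin cardinal such that:*

* *$u\in H_{\aleph_1}^N$ and $A\cap H_{\aleph_1}^N\in N$;*
* *$(H_{\aleph_1}^N,\in,A\cap H_{\aleph_1}^N)\prec(H_{\aleph_1},\in,A)$;*
* *$j(A\cap H_{\aleph_1}^N)\subset A$ for every countable iteration $j$ of $N$.*

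*Proof.* By coding, assume $A\subset\omega^\omega$. Choose a Woodin cardinal $\delta$ and an inaccessible $\kappa>\delta$. By Fact 0.5, choose $\kappa^+$-homogeneous trees $R,U$ projecting to $A$ and to its complement. Choose a measurable $\lambda>\kappa$ with $R,U\in V_\lambda$. Let $Y\prec H_\chi$ be countable and contain all these objects and $u$. Let $N$ be the collapse of $Y\cap V_\kappa$.

Suppose $Y\subset Y'\prec H_\chi$, where $Y'$ is countable and $Y'\cap V_\kappa=Y\cap V_\kappa$. Then every iteration of $N$ lifts to an iteration of the collapse of $Y'\cap V_\lambda$, which is wellfounded by Fact 0.4. In particular $N$ is iterable. Only the last clause remains.

Let $x\notin A$. The homogeneity measures of $U$ along $x$ belong to $Y$ and form a countably complete tower. So there is $f$ with $(x,f)\in[U]$ such that each $f{\restriction}n$ lies in all the corresponding measure one sets in $Y$. Let $Y'$ consist of the values $g(f{\restriction}n)$ for functions $g\in Y$ and $n\in\omega$. By the completeness of the measures, $Y'\cap V_\kappa=Y\cap V_\kappa$.

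Let $\bar R,\bar U$ be the images of the trees under the collapse of $Y'$, and lift $j$. Then $x\in p[\bar U]\subset p[j(\bar U)]$. The projections of $j(\bar R)$ and $j(\bar U)$ are disjoint, by absoluteness of wellfoundedness. The first of them contains $j(A\cap N)$, so $x\notin j(A\cap N)$. ∎

**3.1.2. Definition.** A *system* is a tuple $\mathfrak S=(\delta,S,\dot F,\vec x,\mu)$ with the following properties. Here $j$ denotes the generic ultrapower embedding.

1. $\delta$ is Woodin, $S\in\mathbb Q_{<\delta}$, and $\dot F$ is a name, in the Boolean completion of the tower below $S$, for a filter on the poset of ground model labels.
2. The poset $P=\{(b,h):0<b\le\|h\in\dot F\|\}$, ordered coordinatewise and labelled by $h$, is a splitter.
3. $\vec x$ is an $\omega_1$-sequence of subsets of $\omega$, and the name $\dot x=j(\vec x)(\omega_1^V)$ obeys the labels of $P$.
4. $\mu$ is a P-measure and $j(\mu)$ is aligned.

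The map $(b,h)\mapsto b$ is a dense embedding, so forcing with $P$ is the same as forcing with the tower below $S$. Increasing $b$ cannot increase $e(b,h)$. By Lemma 1.1.3 and the elementarity of $j$, *the entries of $\vec x$ form a splitting family*.

From now on, iterations of a model with a system use generic filters on the images of $P$. The same letter denotes an iteration and its embedding.

Suppose that $M$ is countable in a model $N$, both carry systems, and $k:M\to M^*$ is an iteration in $N$ of length $\omega_1^N$. Then $\omega_1^{M^*}=\omega_1^N$. For every iteration $j$ of $N$, the iteration $j(k)$ extends $k$. If $j$ has limit length, then $j(k)$ is the union of the images of $k$ under the proper initial segments of $j$. I refer to this as *continuity*.

In particular, forcing with $P^N$ adds an $M^*$-generic filter $\dot G_k\subset P^{M^*}$, namely the filter used by $j(k)$ at stage $\omega_1^N$.

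**3.1.3. Definition.** The iteration $k$ is *faithful* in $N$ if $k(\vec x^M)=\vec x^N$ and, for every $p\in P^{M^*}$, the pair
$$\iota_k(p)=\bigl(\|p\in\dot G_k\text{ and }h_p\in\dot F^N\|,\ h_p\bigr)$$
belongs to $P^N$ and satisfies $e^N(\iota_k(p))\le e^{M^*}(p)$.

The map $\iota_k$ preserves order, labels and the largest element.

**3.1.4. Lemma.** *Suppose that $k:M\to M^*$ is faithful in $N$ and $l$ is faithful in $M^*$. Then $P^N$ forces $\dot G^N_l=\dot G_l^{M^*}/\dot G_k$. Moreover $\iota_k(\iota^{M^*}_l(p))\le\iota^N_l(p)$ for all $p$, and $l$ is faithful in $N$.*

*Proof.* Since $M^*$ is a direct limit, $j(l)$ is the image of $l$ under the part of $j(k)$ starting at stage $\omega_1^N$. That part begins with the ultrapower by $G_k$, and its later steps only extend the image of $l$. This proves the first assertion. The inequality follows from it. Its two sides have the same label, so faithfulness follows too. ∎

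### 3.2. Building systems

A *rule* is a nonempty set of sequences of countable length, consisting of hereditarily countable sets, which is closed under initial segments and unions of countable chains and has no maximal element. A *run* is an $\omega_1$-sequence whose proper initial segments belong to the rule. Its entries are called *moves*.

**3.2.1. Lemma.** *Assume $\diamondsuit$, let $\delta$ be Woodin, and let $\mathcal R$ be a rule. There are a run $\vec c$ and a P-measure $\mu$ with the following property.*

*Let $Q\in V_\delta$ be a splitter and $\dot c\in V_\delta$ a $Q$-name. Suppose that for a sufficiently large regular $\theta<\delta$:*

$(\dagger)$ *for club many countable $Y\prec H_\theta$, every generic interpretation of the collapse of $\dot c$ over the collapse of $Y$ is a legal move after $\vec c{\restriction}(Y\cap\omega_1)$.*

*Then there are $S\in\mathbb Q_{<\delta}$ and a name $\dot K$ below $S$ such that:*

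1. *$S$ forces that $\dot K\subset Q$ is generic and $j(\vec c)(\omega_1^V)=\dot c/\dot K$;*
2. *if $\dot F$ names the filter generated by the labels of $\dot K$, then clauses (1), (2) and (4) of Definition 3.1.2 hold;*
3. *for each $q\in Q$, the pair $(\|q\in\dot K\|,h_q)$ is in $P$, and its value of $e$ is at most $e(q)$.*

*Proof.* Along with the run, build a continuous increasing sequence of countable algebras $\mathcal B_\alpha\subset\mathcal P(\omega)$ containing the finite sets. Build also diffuse probability measures $\mu_\alpha$ on them which extend one another. Their union will be $\mu$. Note that on any finite subalgebra, $\mu_\alpha$ agrees with a finitely supported probability measure whose support lies as far out as we wish.

Suppose that the diamond guess at $\alpha$ codes a structure isomorphic to $(\bar H,\in,\bar Q,\bar q,\bar c)$, where:

* $\bar H$ is a countable model of ZFC without power set;
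* in $\bar H$, $\bar Q$ is a splitter, $\bar q\in\bar Q$, and $\bar c$ is a $\bar Q$-name;
* $\mathcal P(\omega)\cap\bar H=\mathcal B_\alpha$ and $\mu_\alpha\in\bar H$.

Then choose an $\bar H$-generic filter $K_\alpha\subset\bar Q$ containing $\bar q$, and make the move $\bar c/K_\alpha$ if it is legal. In all other cases make any legal move.

When $K_\alpha$ is defined, we also extend the measure in a special way. Let $i\in2$ and $\varepsilon>0$, and let $\langle\rho_{l,m}:m\in\omega\rangle$, for $l<v$, be sequences of probability measures in $\bar H$. I claim that there is a finitely supported probability measure $\lambda$, with support arbitrarily far out, which agrees with $\mu_\alpha$ on any prescribed finitely many sets and satisfies
$$\int\rho^i_{l,m}(K_\alpha)\,d\lambda(m)\ge\inf_{q\in K_\alpha}\int\rho_{l,m}(z^i_q)\,d\mu_\alpha(m)-2\varepsilon\qquad(l<v).$$

To see this, work in $\bar H$ and take any $q$ with $e(q)<\varepsilon/v$. Choose $\lambda$ with the required support and agreement, so that its integrals of the functions $m\mapsto\rho_{l,m}(z^i_q)$ are within $\varepsilon$ of those of $\mu_\alpha$. Apply the definition of $e(q)$ to the probability measure $v^{-1}\sum_l\int\rho_{l,m}\,d\lambda(m)$. This gives $q'\le q$ such that
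$$\int\rho_{l,m}(L^i(q,r))\,d\lambda(m)<\varepsilon\qquad\text{for all }r\le q'\text{ and }l<v.$$
Such conditions $q'$ are dense, so one of them is in $K_\alpha$. Infima along $K_\alpha$ commute with finite sums, and the claim follows.

Diagonalize to get measures $\lambda_n$ with disjoint finite supports which converge to $\mu_\alpha$ on $\mathcal B_\alpha$. Here $\lambda_n$ is chosen by the claim for $i=n\bmod2$, $\varepsilon=2^{-n}$ and the first $n+1$ sequences in an enumeration of those in $\bar H$. Let $w^i$ be the union of the supports of the $\lambda_{2n+i}$.

Extend $\mu_\alpha$ by an ultrafilter limit of $(\lambda_{2n}+\lambda_{2n+1})/2$ to a countable algebra containing $w^0$, $w^1$ and all sets $\{m:\rho^i_m(K_\alpha)>t\}$, for $i\in2$, $t$ rational and $\langle\rho_m\rangle\in\bar H$. However the construction continues, the measure $y\mapsto2\mu(y\cap w^i)$ will extend $\mu_\alpha$ and satisfy $(*)$ for $K_\alpha$ and all sequences in $\bar H$.

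Finish each stage $\alpha$ by treating the $\alpha$-th sequence $\langle B_n\rangle$ of subsets of $\omega$, in an enumeration given by CH. Add its terms to the algebra, extending the measure arbitrarily. If the sequence is decreasing, choose measures $\lambda_n$ with disjoint finite supports which converge to the current measure and such that $\lambda_n$ agrees with it on $B_n$. Use their ultrafilter limit to add the pseudointersection $\bigcup_n(B_n\cap\operatorname{supp}\lambda_n)$. This makes $\mu$ a P-measure on all of $\mathcal P(\omega)$.

Now let $Q$ and $\dot c$ be given. For $q\in Q$, let $S_q$ consist of the models $Y$ from $(\dagger)$ which contain $q$ and the whole construction, and for which the guess at $Y\cap\omega_1$ is isomorphic to $(Y,\in,Q,q,\dot c)$. Each $S_q$ is stationary: take a continuous increasing $\omega_1$-chain of models in a given club, code its union by a subset of $\omega_1$, and apply $\diamondsuit$.

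Put $S=\bigcup_qS_q$ and $\dot K=j(\langle K_\alpha\rangle)(\omega_1^V)$. The condition $S$ forces $j''H_\theta\in j(S)$, and the collapse of $j''H_\theta$ is $H_\theta$. By elementarity, (1) holds and $j(\mu)$ is aligned. Also $S_q\Vdash q\in\dot K$.

It remains to compute $e$ in $P$. Call $q$ a *reduction* of $b$ if $b\wedge\|q'\in\dot K\|\ne0$ for all $q'\le q$. In that case
$$e(b\wedge\|q\in\dot K\|,h_q)\le e(q).$$
Indeed, if $q'\le q$ is a witness in Definition 1.1.2 for given $i,\rho,\varepsilon$, then so is $(b\wedge\|q'\in\dot K\|,h_{q'})$, because the label of any extension of this pair is above $h_r$ for some $r\le q'$. Taking $b=1$ gives (3) and $e(1)=0$.

Finally, given $(b,h)\in P$, strengthen $b$ so that it forces some $q_0$ with $h_{q_0}\le h$ into $\dot K$. By genericity of $\dot K$, there is a reduction of $b$ below $q_0$. All its extensions are reductions of $b$ as well. Since $Q$ is a splitter, so is $P$. ∎

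### 3.3. The poset

**3.3.1. Definition.** By recursion on rank, $\mathbb P$ consists of the triples $\mathbf p=(M,\mathfrak S,X)$ such that $M$ is a countable iterable model of ZFC, $\mathfrak S$ is a system in $M$, and $X\in M$ is a function with the following properties.

* Its domain consists of elements of $\mathbb P\cap H_{\aleph_1}^M$.
* For $\mathbf r\in\operatorname{dom}X$, the value $k=X(\mathbf r)$ is an iteration of $\mathbf r$ which is faithful in $M$, and $k(X_{\mathbf r})\subset X$.

Put $\mathbf q<\mathbf p$ if $\mathbf p\in\operatorname{dom}X_{\mathbf q}$.

This relation is transitive, and $\mathbb P$ is definable over $H_{\aleph_1}$. Iterable models are $\Sigma^1_2$-correct, by Shoenfield's theorem applied to an iterate of uncountable height. So they compute iterability and membership in $\mathbb P$ correctly, and countable iterates of conditions are conditions.

The poset $\mathbb P$ is nonempty. In a model from Lemma 3.1.1, apply Lemma 3.2.1 to the rule whose moves are arbitrary subsets of $\omega$. Let $Q$ be Cohen forcing, with labels $(s^0,s^1,\omega\setminus n)$ where $s^0\cup s^1=n$, and let $\dot c$ name the generic set. Here $e$ is identically zero: one can color all but an arbitrarily small part of $\rho^{\rm at}{\restriction}z$ with color $i$, and no diffuse mass is ever lost. Take the run for $\vec x$, and let $X=\emptyset$.

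A *chain* is a strictly decreasing sequence $\langle\mathbf p_\xi\rangle$ of conditions of limit length. Write $k_{\xi\zeta}=X_{\mathbf p_\zeta}(\mathbf p_\xi)$ for $\xi<\zeta$.

A *coherent family* for the chain consists of iterations $k_\xi$ of the conditions $\mathbf p_\xi$, all of the same length, such that $k_\zeta(k_{\xi\zeta})=k_\xi$ for $\xi<\zeta$. Write $M^*_\xi$ for the last model of $k_\xi$, and $P^*_\xi$ for its splitter. Then $k_\xi$ is faithful in $M^*_\zeta$. By continuity, the iterations $k_\xi=\bigcup_\zeta k_{\xi\zeta}$ form a coherent family, called the *canonical* one.

A sequence of $M_\xi^*$-generic filters $G_\xi\subset P^*_\xi$ is *coherent* if $G_\xi=\dot G_{k_\xi}/G_\zeta$ whenever $\xi<\zeta$.

**3.3.2. Lemma.** *For every coherent family, the disjoint union $\Sigma$ of the labelled posets $P^*_\xi$ can be made a presplitter, with $d=e$ on each $P^*_\xi$, so that the following holds. Every directed $K\subset\Sigma$ meeting all sets in $\mathcal D$ determines a coherent sequence of generic filters with $K\cap P_\xi^*\subset G_\xi$. If the chain and the iterations are countable, then so is $\mathcal D$.*

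*Proof.* For $\xi<\zeta$, $p\in P^*_\xi$ and $q\in P^*_\zeta$, put $q\le p$ if $q\le\iota_{k_\xi}(p)$ in $M^*_\zeta$. This is transitive by Lemma 3.1.4. The largest element is that of $P^*_0$.

Say that $q\in P^*_\zeta$ *secures* $p\in P^*_\xi$ if $\xi\le\zeta$ and $q$ forces $p$ into the induced generic filter on $P^*_\xi$. By Lemma 3.1.4, this property passes to extensions of $q$ in $\Sigma$. For each $\xi$ and each dense $D\subset P^*_\xi$ in $M^*_\xi$, put into $\mathcal D$ the set of conditions which secure some element of $D$.

To verify Definition 1.2.1 for this set and a given $\sigma\in\Sigma$, choose $\zeta$ above $\xi$ and above the index of $\sigma$. In $M^*_\zeta$, the conditions securing an element of $D$ form an open dense subset of $P^*_\zeta$. By faithfulness, the image of $\sigma$ in $P^*_\zeta$ has the same label as $\sigma$ and no larger value of $e$. So $M^*_\zeta$ contains the required lottery.

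Given $K$, let $G_\xi$ consist of the elements of $P^*_\xi$ secured by members of $K$. This set is upward closed, its elements are pairwise compatible, and it meets all dense sets in $M^*_\xi$. Hence it is a generic filter. Lemma 3.1.4 gives $\dot G_{k_\xi}/G_\zeta\subset G_\xi$, and equality follows since both filters are generic. ∎

### 3.4. Three constructions

The next three lemmas are proved by the same procedure, which I describe first.

Work in a model $N$ from Lemma 3.1.1 in which the given data are hereditarily countable. Specify a rule which builds either one iteration $k$ of a condition $\mathbf p$, or a coherent family $\langle k_\xi\rangle$ for a chain. At each limit stage, the move is the generic filter, or the coherent sequence of generic filters, to be used next.

Take the run given by Lemma 3.2.1. It produces iterations of length $\omega_1^N$. Let $\Sigma$ be the presplitter given by Theorem 2.1.3 in the first case and by Lemma 3.3.2 in the second. Let $Q=Q(\Sigma)$, and let $\dot c$ name the filter or filters determined by the first coordinates of the generic. In each application $(\dagger)$ holds. This is because the collapse of $Y$ sends the final iterations to those built before stage $Y\cap\omega_1$, and genericity, coherence and thinness are absolute.

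We obtain $S$, $\dot F$ and $\mu$. Let $\vec x$ be the common image of the old sequences $\vec x$ under the iterations. By Lemma 3.2.1(1), the filters $\dot G_k$ or $\dot G_{k_\xi}$ are exactly those determined by $\dot K$. This has two consequences.

* The name $\dot x$ of $N$ has the same value as the name $\dot x$ of each last model. So it obeys the new labels; in the first case use Theorem 2.1.3(2). Thus we have a system $\mathfrak S$ in $N$.
* For every $p$ in the splitter of a last model, $(\|(p,0)\in\dot K\|,h_p)\le\iota(p)$. By Lemmas 1.2.2 and 3.2.1(3), the iterations are faithful in $N$.

For a chain, let $X=\bigcup_\xi k_\xi(X_{\mathbf p_\xi})$. This is an increasing union of functions, and $X(\mathbf p_\xi)=k_\xi$. For one iteration, let $X$ be $k(X_{\mathbf p})$, with the pair $(\mathbf p,k)$ added unless $\mathbf p$ is already in its domain. By Lemma 3.1.4, $\mathbf q=(N,\mathfrak S,X)$ is a condition below the given ones.

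**3.4.1. Lemma.** *For every $\mathbf p\in\mathbb P$ and every real $b$ there is $\mathbf q<\mathbf p$ whose model contains $b$ and a sequence $\vec a$ satisfying (T2) and (T3) over the last model of $X_{\mathbf q}(\mathbf p)$.*

*Proof.* In $N$, use Lemma 2.1.2 to choose $\vec a$ thin over the model and measure of $\mathbf p$. The rule is to iterate $\mathbf p$ so that $\vec a$ stays thin over every model, with the corresponding image of the measure. Theorem 2.1.3 provides legal moves. Thinness passes to direct limits, since every real of a limit model appears earlier and the measures extend one another.

So $\vec a$ is thin over the last model $M^*$ of $k$, and the procedure applies. The last model of $X_{\mathbf q}(\mathbf p)$ is either $M^*$ or an element of $M^*$. ∎

**3.4.2. Lemma.** *Let $\langle\mathbf p_\xi\rangle$ be a countable chain, $\langle k_\xi\rangle$ its canonical family, and $\langle G_\xi\rangle$ a coherent sequence of generic filters. There is $\mathbf q$ below the chain such that each $X_{\mathbf q}(\mathbf p_\xi)$ extends $k_\xi$ and uses $G_\xi$ in the next step. In particular, $\mathbb P$ is $\sigma$-closed.*

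*Proof.* By coherence, we may pass to a cofinal subchain and assume that the length is $\omega$.

Any coherent family $\langle k_n\rangle$ of countable length can be prolonged along any coherent sequence $\langle G_n\rangle$, as follows. Let $k'_m$ be $k_m$ followed by the ultrapower by $G_m$. For $n<m$, the iteration $k'_m(k_{nm})$ of $\mathbf p_n$ properly extends $k'_n$. For $m<m'$, the iteration $k'_{m'}(k_{nm'})$ is the image of $k_{nm}$ under $k'_{m'}(k_{mm'})$, so it properly extends $k'_m(k_{nm})$. By continuity, the iterations
$$k''_n=\bigcup_{m>n}k'_m(k_{nm})$$
form a coherent family. Increasing unions of coherent families are coherent for the same reason.

The rule starts from the canonical family, and its first move is the given sequence of filters. Every later move is an arbitrary coherent sequence of generic filters for the current family. After each move the family is prolonged as above, and at limit stages we take unions. Legal moves exist by Lemma 3.3.2, and the procedure gives $\mathbf q$. ∎

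Let $\Gamma\subset\mathbb P$ be generic over $L(\mathbb R)$. Since $L(\mathbb R)$ satisfies DC, no reals are added. For $\mathbf p\in\Gamma$, let $k_{\mathbf p}$ be the union of the iterations $X_{\mathbf q}(\mathbf p)$ for $\mathbf q\in\Gamma$, $\mathbf q<\mathbf p$. This is an iteration of length $\omega_1$, and $k_{\mathbf q}(X_{\mathbf q}(\mathbf p))=k_{\mathbf p}$.

**3.4.3. Lemma.** *In $L(\mathbb R)[\Gamma]$, every rule has a run of the form $k_{\mathbf q}(t)$, where $\mathbf q\in\Gamma$ and $t$ belongs to the model of $\mathbf q$.*

*Proof.* Suppose $\mathbf p$ forces that $\dot{\mathcal U}$ is a rule. Let
$$A=\{(\mathbf r,u):\mathbf r\le\mathbf p,\ \mathbf r\Vdash u\in\dot{\mathcal U}\},$$
and take $N$ from Lemma 3.1.1 for $A$ and $\mathbf p$. In $N$ use the following rule.

* At nonlimit stages, play pairs $(\mathbf p_\xi,u_\xi)\in A$, with the conditions strictly decreasing and the sequences $u_\xi$ strictly increasing.
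* At a limit stage, play any coherent sequence of generic filters for the canonical family of the chain built so far. The next condition must use these filters as in Lemma 3.4.2.

Legal moves exist by Lemmas 3.3.2 and 3.4.2 and the elementarity of $H_{\aleph_1}^N$. The procedure, applied to the canonical family of the whole chain, gives a condition $\mathbf q$. Let $t=\bigcup_\xi u_\xi$.

Let $\mathbf r<\mathbf q$ and $j=X_{\mathbf r}(\mathbf q)$. Every pair on the sequence $j(\langle\mathbf p_\xi,u_\xi\rangle_\xi)$ belongs to $A$. Its first coordinate belongs to $\operatorname{dom}j(X_{\mathbf q})\subset\operatorname{dom}X_{\mathbf r}$, and so is above $\mathbf r$. Hence $\mathbf r$ forces all proper initial segments of $j(t)$ into $\dot{\mathcal U}$. It follows that $\mathbf q$ forces $k_{\mathbf q}(t)$ to be a run. ∎

### 3.5. The end of the proof

Work in $L(\mathbb R)[\Gamma]$. The sequences $\vec x$ of the conditions in $\Gamma$ extend one another, and their union has length $\omega_1$. By Lemma 3.4.1, every infinite $b\subset\omega$ belongs to the model of some condition in $\Gamma$. By the remark after Definition 3.1.2, it is split by an entry of that condition's sequence $\vec x$. So there is a splitting family of size $\aleph_1$.

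Now let $\vec y$ be any $\omega_1$-sequence of subsets of $\omega$. Its proper initial segments form a rule. By Lemma 3.4.3, $\vec y=k_{\mathbf p}(t)$ for some $\mathbf p\in\Gamma$ and some $t$. By genericity there are $\mathbf q<\mathbf p$ in $\Gamma$ and $\vec a$ as in Lemma 3.4.1. In the model of $\mathbf q$, no entry of $X_{\mathbf q}(\mathbf p)(t)$ splits all of the sets
$$\{a_n:n\in I\},\qquad I\text{ a progression}.$$
The embedding $k_{\mathbf q}$ fixes $\vec a$ and sends $X_{\mathbf q}(\mathbf p)(t)$ to $\vec y$. So no entry of $\vec y$ splits all of these countably many sets.

To obtain the axiom of choice, force with the sequences of reals of length less than $\omega_2$, ordered by extension. I claim that this adds no $\omega_1$-sequences of reals.

Each condition is coded by an $\omega_1$-sequence of reals, and hence by a hereditarily countable pair $(\mathbf p,t)$. A code supplies a surjection from $\omega_1$ onto the length of the condition. So a decreasing sequence of at most $\omega_1$ conditions, given by codes, has a lower bound. Now take a condition and a name for an $\omega_1$-sequence of reals. Consider the countable sequences of codes for decreasing conditions below the given one, in which the $\xi$-th condition decides the $\xi$-th value. They form a rule. By Lemma 3.4.3 this rule has a run, and a lower bound for the run decides the whole sequence. This proves the claim.

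In the resulting model the reals are a surjective image of $\omega_2$. Every set is definable from ordinals, a real and the two generic objects, so ZFC holds. The first two paragraphs of this subsection give $\mathfrak s=\aleph_1$ and $\mathfrak s_\omega>\aleph_1$. Since $\mathfrak s_\omega\le\mathfrak c\le\aleph_2$, Theorem 0.2 is proved. ∎

Finally, $\mathfrak s(\mathfrak{pr})$ is the least size of a family of functions $f:\omega\to\omega$ such that every infinite set meets all fibers $f^{-1}\{n\}$ of one of them infinitely. Apply (T2) to $\pi_m=\min(f,m)$. It shows that the range of $\vec a$ does not have this property for any $f$ in the relevant model. The argument above therefore also gives $\mathfrak s<\mathfrak s(\mathfrak{pr})=\aleph_2$.

## References

[Bl] A. Blass, *Combinatorial cardinal characteristics of the continuum*, Handbook of Set Theory, Springer, 2010.

[Br] J. Brendle, *Around splitting and reaping*, Comment. Math. Univ. Carolin. 39 (1998), 269–279.

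[BR] J. Brendle and D. Raghavan, *Bounding, splitting, and almost disjointness*, Ann. Pure Appl. Logic 165 (2014); arXiv:1211.5170.

[KW] A. Kamburelis and B. Węglorz, *Splittings*, Arch. Math. Logic 35 (1996), 263–277.

[L1] P. Larson, *The Stationary Tower*, American Mathematical Society, 2004.

[L2] P. Larson, *Forcing over models of determinacy*, Handbook of Set Theory, Springer, 2010.

[MRS] H. Mildenberger, D. Raghavan and J. Steprāns, *Splitting families and complete separability*, Canad. Math. Bull. 57 (2014); arXiv:1204.1810.

[R] D. Raghavan, *The density zero ideal and the splitting number*, Ann. Pure Appl. Logic 171 (2020).

[Sc] J. Schilhan, *Universal domination and idealized forcing*, arXiv:2608.18964.

[Sh] S. Shelah, *On cardinal invariants of the continuum*, Contemp. Math. 31 (1984), 183–207.

[SZ] S. Shelah and J. Zapletal, *Canonical models for $\aleph_1$-combinatorics*, Ann. Pure Appl. Logic 98 (1999); arXiv:math/9806166.

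[W] W. H. Woodin, *The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal*, de Gruyter, 1999.

[Z] J. Zapletal, *Isolating cardinal invariants*, J. Math. Log. 3 (2003); arXiv:math/0106202.
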